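\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Sym}{\mathbb{X}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\veps}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\sh}{\mathsf{H}}
\newcommand{\bh}{\mathsf{h}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
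\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}

\title{Poisson geodesics are a factor of i.i.d.,\\
the ideal Poisson--Voronoi tessellation is not}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a noncompact connected semisimple linear Lie group and let $H$ be a proper closed unimodular subgroup. The Poisson point processes on the spaces $G/H$ include the Poisson geodesics, hyperplanes and horoballs of hyperbolic space. We show that such a process is an equivariant function of the Poisson point process on $G$ if and only if $H$ is compact or has a cocompact undistorted cyclic subgroup. In particular, Poisson geodesics are such a factor, while the ideal Poisson--Voronoi tessellation of a symmetric space of noncompact type never is. The construction glues orbit segments of increasing length, and the obstruction is a description of the process that has arbitrarily small entropy. We also show that the process is a weak limit of factors if and only if $H$ is amenable.
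\end{abstract}

\section{Introduction}

\subsection{Poisson processes of unbounded objects}\label{sub:objects}

Throughout the paper, $G$ is a noncompact connected semisimple Lie group, realized as a closed subgroup of $\mathrm{SL}_N(\R)$, and $H\neq G$ is a closed unimodular subgroup. The manifold $G/H$ carries a $G$-invariant Radon measure $\nu$, unique up to scaling. For $u>0$, let $\Xi_u$ denote the Poisson point process (PPP) on $G/H$ with intensity measure $u\nu$. More generally, a \emph{coset process} is a simple point process on $G/H$ whose law is $G$-invariant and whose intensity measure is $u\nu$ for some $0<u<\infty$.

If $G=\mathrm{SO}_0(n,1)$ and $H$ is the stabilizer of a geodesic of $\Hyp^n$, then $\Xi_u$ is the Poisson line process, cf.\ \cite{BJST09}. The stabilizers of a hyperplane and of a horoball give the Poisson hyperplane and horoball processes.

Another example comes from Voronoi tessellations of vanishing intensity \cite{BCP22,DCELU23,FMW23}. Let $\Sym$ be a symmetric space of noncompact type and let $G$ be the identity component of its isometry group. Let $P$ be a minimal parabolic subgroup and let $U$ be the kernel of the modular function of $P$. Then $U$ is unimodular, and $G/U$ is identified with a $G$-orbit of Busemann functions on $\Sym$ (see Section \ref{sec:ipvt}). Given the PPP $\Xi_u$ on $G/U$, let
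\begin{equation}\label{eq:cells}
C_b:=\{x\in\Sym : b(x)<b'(x)\text{ for all }b'\in\Xi_u\setminus\{b\}\},\qquad
\cV:=\Sym\setminus\bigcup_{b\in\Xi_u}C_b .
\end{equation}
The sets $C_b$ are the open cells of the \emph{ideal Poisson--Voronoi tessellation}, cf.\ \cite[Definition 1.3]{FMW23}. We encode the tessellation by the closed set $\cV$ of its walls.

All of these processes consist of independent objects, but the objects have no centre at which their randomness could be stored. Our aim is to decide which of them can nevertheless be generated from independent randomness spread over $G$.

\subsection{Poisson factors and weak Poisson factors}

Let $\Pi$ be the PPP on $G\times[0,1]$ whose intensity is the product of Haar and Lebesgue measure. We regard the second coordinate as a mark and let $G$ act on the first one from the left. A measurable map $\Phi$ between Borel $G$-spaces, the first of which carries an invariant law, is called equivariant if for every $g\in G$ we have $\Phi(g\omega)=g\Phi(\omega)$ almost surely.

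\begin{definition}[Factors]
A random element of a Borel $G$-space is
\begin{enumerate}[(i)]
\item a \emph{Poisson factor} if it has the law of $\Phi(\Pi)$ for an equivariant map $\Phi$;
\item a \emph{weak Poisson factor} if it has the law of $\Phi(Z)$, where $\Phi$ is equivariant and $Z$ is a limit in law of Poisson factors with values in some compact metrizable $G$-space;
\item a \emph{$\Gamma$-factor of i.i.d.}, for a lattice $\Gamma\le G$, if it has the law of a $\Gamma$-equivariant function of i.i.d.\ random variables indexed by $\Gamma$.
\end{enumerate}
\end{definition}

Poisson factors are the factors of i.i.d.\ of the continuous group $G$. By cutting $\Pi$ along the translates of a fundamental domain, we see that a Poisson factor is a $\Gamma$-factor of i.i.d.\ for every lattice $\Gamma$.

\subsection{Statements of results}

Let us call $H$ \emph{line-like} if it contains an element $a$ such that $H/\langle a\rangle$ is compact and $\Ad(a)$ has an eigenvalue of modulus different from $1$. The second requirement says that $\langle a\rangle$ is undistorted in $G$. For instance, the stabilizer of a geodesic in a symmetric space of noncompact type is line-like.

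\begin{theorem}[Main result]\label{thm:main}
The following conditions are equivalent.
\begin{enumerate}[(A)]
\item The PPP $\Xi_u$ on $G/H$ is a Poisson factor for every $u>0$.
\item Some coset process on $G/H$ is a $\Gamma$-factor of i.i.d.\ for some cocompact lattice $\Gamma\le G$.
\item $H$ is compact or line-like.
\end{enumerate}
\end{theorem}

For (C)$\implies$(A) we start from a PPP of orbit segments $(xa^i)_{0\le i<T}$. We match the segments in pairs and replace each pair by a single segment that shadows both of its members. Exponential instability lets a segment reach a huge number of partners at the price of a tiny perturbation, so the errors are summable when the procedure is repeated.

For (B)$\implies$(C) we observe that $O(R)$ digits suffice to follow a coset up to distance $R$. If the volume of this piece of the coset grows faster than $R$, then the process has descriptions of arbitrarily small entropy, which is impossible for a factor of i.i.d.

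\begin{theorem}[Ideal Poisson--Voronoi tessellations]\label{thm:ipvt}
The ideal Poisson--Voronoi tessellation of a symmetric space of noncompact type is not a Poisson factor. It is not even a $\Gamma$-factor of i.i.d.\ for any cocompact lattice $\Gamma\le G$.
\end{theorem}

If weak limits are allowed, the dividing line is a different one.

\begin{theorem}[On the role of amenability]\label{thm:weak}
The following conditions are equivalent.
\begin{enumerate}[(A)]
\item The PPP $\Xi_u$ on $G/H$ is a weak Poisson factor for every $u>0$.
\item Some coset process on $G/H$ is a weak Poisson factor.
\item $H$ is amenable.
\end{enumerate}
\end{theorem}

The implication (C)$\implies$(A) of Theorem \ref{thm:weak} is essentially known (see Section \ref{subsub:weak}), and our contribution is the converse. Taking $H$ to be a lattice, we find that a uniformly translated periodic packing of a symmetric space of noncompact type is never a weak Poisson factor. All three possible behaviours occur in hyperbolic space.

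\begin{corollary}[Hyperbolic space]\label{cor:hyp}
In $\Hyp^n$, $n\ge2$, at every intensity,
\begin{enumerate}[(i)]
\item the Poisson line process is a Poisson factor;
\item the Poisson horoball process is a weak Poisson factor but not a Poisson factor;
\item for $2\le k<n$, the Poisson process of totally geodesic $k$-planes is not a weak Poisson factor.
\end{enumerate}
\end{corollary}

\subsection{Related literature}

\subsubsection{Weak factors and fixed price}\label{subsub:weak}

Fr\k{a}czyk, Mellick and Wilkens \cite{FMW23} prove fixed price one in higher rank by realizing the ideal Poisson--Voronoi tessellation as a weak factor of the Poisson process. Mellick \cite{M23} shows that the Poisson process weakly factors onto the Cox process driven by $G/H$ for closed amenable unimodular $H$. For countable groups, Bevilacqua and Bowen \cite{BB25} show that Poisson suspensions of limit-amenable actions are weakly contained in Bernoulli shifts.

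These results leave two questions: whether the weak limit can be replaced by a factor map, and whether amenability is needed. Theorems \ref{thm:main}--\ref{thm:weak} answer both for semisimple groups. We are not aware of an earlier answer to the first question, even for the geodesics or the ideal tessellation of $\Hyp^2$. It is known that weak limits of factors of i.i.d.\ need not be factors in general, see \cite{L17}. On the second question, the closest result is due to Bowen, Michelen and Perkins \cite{BMP26}. They use the annealed entropy of a free subgroup to show that periodic packings of $\Hyp^2$ are not weak Poisson factors.

\subsubsection{Factors as almost sure limits}

Sly and Zhang \cite{SZ22} obtain the stationary voter model as an almost sure limit of factors of i.i.d. Borb\'enyi, R\'ath and Rokob \cite{BRR23} do so for random interlacements. They repeatedly match and concatenate finite random walks, using an equivariant form of the soft local time method of Popov and Teixeira \cite{PT15}. We use the length-doubling scheme of \cite{BRR23}, and our Lemma \ref{lem:matching} is a continuum version of the matching lemma of that paper. Orbit segments are rigid and cannot be concatenated, so we join them by the shadowing argument familiar from hyperbolic dynamics.

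\subsubsection{Entropic obstructions}

Kerr \cite{K14} proved that Bernoulli actions of sofic groups have completely positive entropy. Lemma \ref{lem:kerr} is a form of his theorem, and we include the short argument. In Section \ref{sec:amen} we distribute the information carried by a rare event among the input variables. This technique appears for discrete structures in the work of Cs\'oka, Harangi and Vir\'ag \cite{CHV20} and in the entropy support maps of Fr\k{a}czyk \cite{F25}. We implement it with the entropy identity that underlies Wu's inequality \cite{W00}.

\section{Setup and notation}

Section \ref{sub:group} collects facts about $G$, and Section \ref{sub:pp} collects facts about point processes.

\subsection{The group}\label{sub:group}

We write $\vol$ and $\vol_H$ for the Haar measures of $G$ and $H$, both of which are two-sided invariant. We normalize $\nu$ so that
\begin{equation}\label{eq:quotient}
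\int_G f\,d\vol=\int_{G/H}\int_H f(gh)\,d\vol_H(h)\,d\nu(gH).
\end{equation}
Since $G$ is connected and $H\ne G$, the measure $\nu$ has no atoms. For compact $K\subset G$ we have
\begin{equation}\label{eq:slice}
\vol_H\{h\in H: gh\in K\}\le \vol_H(K^{-1}K\cap H)<\infty,\qquad g\in G.
\end{equation}

Let $d:=\dim G$, fix a Euclidean norm on the Lie algebra $\mathfrak g$, and put $B_r:=\exp\{X\in\mathfrak g:|X|<r\}$. For small $r,s$ we have
\begin{equation}\label{eq:balls}
B_r^{-1}=B_r,\qquad B_sB_r\subset B_{s+2r},\qquad \vol(B_r)=(c_0+o(1))\,r^d ,
\end{equation}
where $c_0>0$. The function $\ell(g):=\log\max\{\|\Ad(g)\|,\|\Ad(g^{-1})\|\}$ is nonnegative, symmetric, subadditive, continuous and proper. The \emph{growth of $H$ in $G$} is
\[
V(R):=\vol_H\{h\in H:\ell(h)\le R\}.
\]

\begin{lemma}[Growth of subgroups]\label{lem:growth}
We have $V(R)/R\to\infty$ as $R\to\infty$ if $H$ is neither compact nor line-like. The same conclusion holds if $H$ contains an element $a$ such that $\Ad(a)$ is unipotent and is not the identity.
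\end{lemma}

The proof is given in Appendix \ref{app:growth}. We also recall that $G$ has cocompact lattices \cite{B63}. They are finitely generated linear groups, hence residually finite by Malcev's theorem.

\subsection{Point processes}\label{sub:pp}

We identify simple point measures with their supports and write $\Xi(f):=\sum_{y\in\Xi}f(y)$. For the standard properties of PPPs we refer to \cite{LP17}. The total variation norm of a signed measure is denoted by $\|\cdot\|$.

By \emph{auxiliary randomness} we mean a countable family of independent PPPs on $G\times\R_+$ with unit intensity, each point of which carries a sequence of i.i.d.\ uniform labels. Such a family is a Poisson factor. Indeed, form the Voronoi partition of $G$ defined by $\Pi$ and a left-invariant Riemannian metric, breaking ties with a part of the marks. Each point $x$ of $\Pi$ uses the rest of its mark to sample a copy of the family, translates the copy by $x$, and retains the part above its own cell.

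Let $W_r\subset G/H$ denote the image of $B_r$. The next lemma is a form of Korolyuk's theorem.

\begin{lemma}[Small sets rarely contain two points]\label{lem:korolyuk}
Every coset process satisfies
\[
\E\big[\Xi(W_r)\,\ind[\Xi(W_r)\ge2]\big]=o(\nu(W_r)),\qquad r\to0 .
\]
\end{lemma}

\begin{proof}
Let $O$ be the closure of $B_1$ and let $r\le1$. By invariance, $\vol(O)$ times the left-hand side equals
\[
\E\sum_{y\in\Xi}\vol\{g\in O: y\in gW_r,\ \Xi(gW_r)\ge2\}.
\]
Only points $y=xH$ with $x\in O^2$ contribute, and their number is integrable. The substitution $g\mapsto g^{-1}x$, together with \eqref{eq:quotient} and \eqref{eq:slice}, bounds each term by a constant times $\nu(W_r)$. Each term vanishes for small $r$, because $\Xi$ is simple and locally finite. Dominated convergence finishes the proof.
\end{proof}

\section{On the role of (non)amenability}\label{sec:amen}

In this section we prove Theorem \ref{thm:weak}. The implication (A)$\implies$(B) is trivial. For completeness we begin with the F{\o}lner argument, cf.\ \cite[Section 3]{M23}.

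\begin{proof}[Proof of Theorem \ref{thm:weak}, (C)$\implies$(A)]
By \cite{EG67}, an amenable $H$ has compact subsets $F_n$ of positive measure such that $\vol_H(KF_n)/\vol_H(F_n)\to1$ for every nonempty compact $K\subset H$. Let $\cX_n$ be a PPP on $G$ with intensity $u/\vol_H(F_n)$. The closed set $Z_n:=\bigcup_{x\in\cX_n}xF_n^{-1}$ is a Poisson factor, and for compact $K\subset G$
\[
-\log\prob(Z_n\cap K=\emptyset)=\frac{u\,\vol(KF_n)}{\vol_H(F_n)}
=u\int_{KH/H}\frac{\vol_H\big((g^{-1}K\cap H)F_n\big)}{\vol_H(F_n)}\,d\nu(gH).
\]
We may take $g\in K$ in the integrand, and then $e\in g^{-1}K\cap H\subset K^{-1}K\cap H$. Hence the integrand tends to $1$ uniformly.

The closed subsets of $G$ with the Fell topology form a compact metrizable $G$-space, in which convergence of these avoidance probabilities implies convergence in law. So $Z_n$ converges in law to the union of the cosets in $\Xi_u$, and this union determines $\Xi_u$ equivariantly.
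\end{proof}

For the converse, let $P$ be a minimal parabolic subgroup of $G$. The space $G/P$ is compact, and by a theorem of Moore \cite{M79} \emph{the stabilizer in $G$ of any probability measure on $G/P$ is amenable}. Thus it is enough to produce an $H$-invariant probability measure on $G/P$.

Let $\mu$ be a compactly supported probability measure on $G$. For a function $f$ and a measure $\theta$ on a $G$-space we write
\[
(\mu*f)(z):=\int f(g^{-1}z)\,d\mu(g),\qquad \mu*\theta:=\int g\theta\,d\mu(g).
\]

\begin{proposition}[Rare events give measures on the boundary]\label{prop:boundary}
Let $Z$ be a limit in law of Poisson factors in a compact metrizable $G$-space. Let $f$ be the indicator of a Borel set, and assume that $m:=\E f(Z)\in(0,1)$. Then there is a probability measure $\theta$ on $G/P$ such that, for all compactly supported probability measures $\mu_1,\mu_2$ on $G$, the variables $F_i:=(\mu_i*f)(Z)$ satisfy
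\begin{equation}\label{eq:boundary}
\|\mu_1*\theta-\mu_2*\theta\|\le\frac{\E|F_1-F_2|}{m}
+\frac{4m+\prob(F_1>0)+\prob(F_2>0)}{m\log(1/m)} .
\end{equation}
\end{proposition}

We first show how this gives the remaining implication.

\begin{proof}[Proof of Theorem \ref{thm:weak}, (B)$\implies$(C)]
Let $\Xi=\Phi(Z)$ be a coset process with intensity $u\nu$, where $Z$ is as in Proposition \ref{prop:boundary}. Apply the proposition to the event $\{\Xi(W_\veps)>0\}$, and denote the resulting objects by $m_\veps$ and $\theta_\veps$. By Lemma \ref{lem:korolyuk},
\begin{equation}\label{eq:meps}
m_\veps=(1+o(1))\,u\nu(W_\veps)\to0,\qquad \veps\to0.
\end{equation}
Let $\theta$ be a weak limit point of $\theta_\veps$ as $\veps\to0$. We fix $h\in H$ and show that $h\theta=\theta$.

Put $\lambda:=\|\Ad(h)\|\ge1$. Since $h$ fixes the coset $H$, we have $hW_\veps\subset W_{\lambda\veps}$. Fix $M\ge\lambda$, let $\mu_1$ be the normalized Haar measure on $B_{M\veps}$, and let $\mu_2:=\mu_1*\delta_h$. Almost surely
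\[
F_1=\int\ind[\Xi(gW_\veps)>0]\,d\mu_1(g),\qquad F_2=\int\ind[\Xi(ghW_\veps)>0]\,d\mu_1(g).
\]
For small $\veps$, all the sets appearing here lie in $W:=W_{3M\veps}$. By \eqref{eq:balls} and a packing argument, $B_{3M\veps}$ is covered by at most $C_M$ left translates of $B_\veps$. Hence $\nu(W)\le C_M\nu(W_\veps)$. As $\prob(F_i>0)\le u\nu(W)$, it follows from \eqref{eq:meps} that the last fraction in \eqref{eq:boundary} tends to $0$.

On the event $\{\Xi(W)\le1\}$ we have $F_1=\Xi(\mu_1*\ind_{W_\veps})$ and $F_2=\Xi(\mu_1*\ind_{hW_\veps})$. Lemma \ref{lem:korolyuk} therefore gives
\begin{equation}\label{eq:F1F2}
\E|F_1-F_2|\le u\,\|\mu_1*\ind_{W_\veps}-\mu_1*\ind_{hW_\veps}\|_{L^1(\nu)}+o(m_\veps).
\end{equation}
By \eqref{eq:balls}, uniformly in $x\in B_{\lambda\veps}$,
\[
\|\mu_1*\delta_{xH}-\mu_1*\delta_{H}\|\le\frac{2\,\vol(B_{M\veps}x\setminus B_{M\veps})}{\vol(B_{M\veps})}\le\Delta_M+o(1),
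\qquad \Delta_M:=2\big((1+2\lambda/M)^d-1\big).
\]
The restrictions of $\nu$ to $W_\veps$ and to $hW_\veps$ have the same mass, and both are mixtures of such point masses $\delta_{xH}$. So the norm in \eqref{eq:F1F2} is at most $(2\Delta_M+o(1))\nu(W_\veps)$. Altogether,
\[
\limsup_{\veps\to0}\|\mu_1*\theta_\veps-\mu_1*(h\theta_\veps)\|\le2\Delta_M .
\]
The support of $\mu_1$ shrinks to $e$, so along a subsequence the two measures converge weakly to $\theta$ and $h\theta$. The norm is lower semicontinuous, whence $\|\theta-h\theta\|\le2\Delta_M$. Letting $M\to\infty$ gives $h\theta=\theta$. By Moore's theorem $H$ is a closed subgroup of an amenable group, so it is amenable.
\end{proof}

We turn to Proposition \ref{prop:boundary}. Let $\phi(x):=x\log x$. For a bounded measurable function $F\ge0$ of a point configuration on $G\times[0,1]$, put
\[
\Ent(F):=\E\phi(F(\Pi))-\phi(\E F(\Pi)).
\]
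Let $\Pi_t$ be a PPP with $t$ times the intensity of $\Pi$, and let $F^t(\omega):=\E F(\omega+\Pi_{1-t})$. The function
\[
\psi(x,y):=\sup_{s\in\R}\big(sy-(e^s-1)x\big),\qquad x,y\ge0,
\]
is nonnegative, lower semicontinuous, convex and subadditive, and it equals $y\log(y/x)-y+x$ for $x>0$. We define a measure on $G$ by
\[
J_F(A):=\int_0^1\int_{A\times[0,1]}\E\,\psi\big(F^t(\Pi_t),F^t(\Pi_t+\delta_z)\big)\,dz\,dt .
\]
It records where in $G$ the information about $F$ is acquired when the points of $\Pi$ are revealed at independent uniform times.

\begin{lemma}[Properties of $J_F$]\label{lem:J} $ $
\begin{enumerate}[(i)]
\item $J_F(G)=\Ent(F)$.
\item $J_{F+F'}\le J_F+J_{F'}$ and $J_{\mu*F}\le\mu*J_F$.
\item If $0\le F\le1$, then $\|\mu*J_F-J_{\mu*F}\|\le-\E\phi(\mu*F)$.
\item If $0\le F,F'\le1$ and $\E F=\E F'=m>0$, then $\|J_F-J_{F'}\|\le\E|F-F'|\log(1/m)+4m$.
\end{enumerate}
\end{lemma}

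\begin{proof}
(i) Assume first that $F$ is bounded away from $0$ and depends only on the points in a set of finite measure. For any bounded function $Q$ of these points, differentiation of the Poisson series gives
\[
\frac{d}{dt}\E Q(\Pi_t)=\int\E[Q(\Pi_t+\delta_z)-Q(\Pi_t)]\,dz .
\]
In particular $\partial_tF^t(\omega)=-\int(F^t(\omega+\delta_z)-F^t(\omega))\,dz$. Since $\phi(y)-\phi(x)-\phi'(x)(y-x)=\psi(x,y)$, we obtain
\[
\frac{d}{dt}\E\phi(F^t(\Pi_t))=\int\E\,\psi\big(F^t(\Pi_t),F^t(\Pi_t+\delta_z)\big)\,dz .
\]
Integration over $t\in[0,1]$ proves (i) in this case.

For general $F$, take sets $E_n\uparrow G\times[0,1]$ of finite measure and let
\[
F_n(\omega):=\tfrac1n+\E F(\omega|_{E_n}+\Pi|_{E_n^c}).
\]
Then $\Ent(F_n)\to\Ent(F)$. For $z\notin E_n$ the integrand that defines $J_{F_n}$ vanishes. For $z\in E_n$, the pair $(F_n^t(\Pi_t),F_n^t(\Pi_t+\delta_z))$ is $(\frac1n,\frac1n)$ plus the conditional expectation of $(F^t(\Pi_t),F^t(\Pi_t+\delta_z))$ given $\Pi_t|_{E_n}$. Subadditivity and Jensen's inequality give $J_{F_n}\le J_F$. Martingale convergence, lower semicontinuity and Fatou's lemma give $J_F(G)\le\liminf J_{F_n}(G)$. This proves (i).

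(ii) The map $F\mapsto F^t$ is linear, and $F\mapsto J_F$ commutes with translations. So the two inequalities follow from the subadditivity and the convexity of $\psi$.

(iii) By (i) and (ii), the norm equals $\Ent(F)-\Ent(\mu*F)=\E\phi(F)-\E\phi(\mu*F)$, and $\phi(F)\le0$.

(iv) Let $F_0:=\min\{F,F'\}$ and $r:=\E(F-F_0)=\frac12\E|F-F'|\le m$. The measure $J_{F_0}+J_{F-F_0}-J_F$ is nonnegative. As $\phi$ is superadditive, its mass is at most $\phi(m)-\phi(m-r)-\phi(r)\le m\log2$. Moreover,
\[
J_{F-F_0}(G)\le r\log(1/r)\le r\log(1/m)+m .
\]
Hence $\|J_F-J_{F_0}\|\le r\log(1/m)+2m$, and the same bound holds for $F'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:boundary}]
Consider pairs $(Z,f)$ in which $Z$ has an invariant law, $f$ is Borel, $0\le f\le1$ and $m=\E f(Z)>0$. Call such a pair \emph{good} if there is a measure $\theta'$ on $G/P$ of mass $\E\phi(f(Z))-\phi(m)$ such that for all $\mu_1,\mu_2$
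\begin{equation}\label{eq:good}
\|\mu_1*\theta'-\mu_2*\theta'\|\le\E|F_1-F_2|\log(1/m)+4m-\E\phi(F_1)-\E\phi(F_2).
\end{equation}
If $Z=\Phi(\Pi)$ is a Poisson factor, then $(Z,f)$ is good by Lemma \ref{lem:J}: we take for $\theta'$ the image of $J_{f\circ\Phi}$ under $g\mapsto gP$.

The prescribed mass and the right-hand side of \eqref{eq:good} are continuous under two kinds of limits. One is convergence of $Z$ in law with $f$ fixed and continuous. The other is convergence of $f(Z)$ in $L^1$ with $Z$ fixed, where we use that convolution by $\mu_i$ is a contraction of $L^1$. By compactness of $G/P$ and lower semicontinuity of the norm, both kinds of limits preserve goodness.

Continuous functions are dense in $L^1$, so the pair in the proposition is good. Its measure $\theta'$ has mass $m\log(1/m)$. We normalize it and use that $-\phi(x)\le\ind[x>0]$ on $[0,1]$.
\end{proof}

\section{Main result follows from doubling and compression}

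Here we reduce Theorem \ref{thm:main} to two statements. The first is proved in Sections \ref{sec:matching} and \ref{sec:doubling}, the second in Section \ref{sec:compress}.

Fix $a\in G$ such that $\Ad(a)$ has an eigenvalue of modulus different from $1$. For a point process $\cX$ on $G$ and an integer $T\ge1$, let
\[
S_T(\cX):=\sum_{x\in\cX}\sum_{i=0}^{T-1}\delta_{xa^i}.
\]

\begin{lemma}[Doubling the length of orbit segments]\label{lem:doubling}
There are $c,r_0>0$, depending on $a$, with the following property. Let $T,L\ge1$ be integers, $\alpha>0$ and $0<r\le r_0$. From a PPP $\cX$ on $G$ with intensity $2\alpha$ and auxiliary randomness one can equivariantly construct a PPP $\cX'$ with intensity $\alpha$, whose points are indexed by a subset of $\cX$, such that for every $f\in C^1_c(G)$
\begin{equation}\label{eq:doubling}
\E\big|S_{2T+2L}(\cX')(f)-S_T(\cX)(f)\big|
\le C_f\Big(\alpha L+\alpha Te^{-cL}+\alpha T^{d+1}r+T\sqrt{\alpha e^{-cL}r^{-d}}\Big).
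\end{equation}
The constant $C_f$ depends only on $f$ and $a$.
\end{lemma}

\begin{proposition}[Superlinear growth excludes factors]\label{prop:compress}
If $V(R)/R\to\infty$, then no coset process on $G/H$ is a $\Gamma$-factor of i.i.d.\ for any cocompact lattice $\Gamma$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(A)$\implies$(B) holds because cocompact lattices exist. (B)$\implies$(C) follows from Proposition \ref{prop:compress} and Lemma \ref{lem:growth}.

Assume (C). Let $A:=\{e\}$ if $H$ is compact, and let $A:=\langle a\rangle$ if $H$ is line-like. In the second case $A$ is discrete, since $\ell(a^k)$ grows linearly in $|k|$. The projection $G/A\to G/H$ is proper, so it maps an invariant PPP to an invariant PPP and multiplies the intensity by a fixed constant. This settles the compact case and reduces the other one to $H=\langle a\rangle$, with $\vol_H$ the counting measure.

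Define
\[
L_n:=(n+1)^2,\qquad T_0:=1,\qquad T_{n+1}:=2T_n+2L_n,\qquad r_n:=r_0T_n^{-d-1}.
\]
Then $2^{-n}T_n$ increases to a finite limit $\tau$. Put $\alpha_n:=2^{-n}u/\tau$, so that $\alpha_nT_n\to u$. Let $\cX_0$ be a PPP with intensity $\alpha_0$, and obtain $\cX_{n+1}$ from $\cX_n$ by Lemma \ref{lem:doubling} with parameters $T_n,L_n,\alpha_{n+1},r_n$. Each step uses fresh auxiliary randomness, and each new point inherits the unused labels of the point that indexes it. Thus the whole sequence is a Poisson factor.

At step $n$ the right-hand side of \eqref{eq:doubling} is $O(n^22^{-n}+C^ne^{-cn^2/2})$ for some constant $C$, which is summable. Applying this to a suitable countable dense family of functions $f$, we see that $S_{T_n}(\cX_n)$ almost surely converges vaguely to a point measure $S$ on $G$. Vague limits commute with translations, so $S$ is a Poisson factor.

It remains to identify the law of $S$. For $0\le f\in C_c(G)$, formula \eqref{eq:quotient} gives
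\[
-\log\E e^{-S_{T_n}(\cX_n)(f)}=\alpha_n\int_{G/H}\sum_{k\in\Z}\Big(1-\exp\Big(-\sum_{i=k}^{k+T_n-1}f(ga^i)\Big)\Big)d\nu(gH).
\]
The diameter of $\{i:f(ga^i)\ne0\}$ is bounded uniformly in $g$. Writing $\bar f(gH):=\sum_{i\in\Z}f(ga^i)$, the sum over $k$ is therefore $T_n(1-e^{-\bar f(gH)})+O(1)$, and it vanishes outside a fixed compact subset of $G/H$. So the expression tends to $u\int(1-e^{-\bar f})\,d\nu$.

This shows that $S$ has the law of $\sum_{gH\in\Xi_u}\sum_{i\in\Z}\delta_{ga^i}$. The image of the support of $S$ in $G/H$ is then a Poisson factor with the law of $\Xi_u$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hyp}]
The stabilizer of a geodesic is line-like. The stabilizer $\mathrm{SO}(n-1)\ltimes\R^{n-1}$ of a horoball is amenable and contains nontrivial unipotent elements, so Lemma \ref{lem:growth} and Proposition \ref{prop:compress} apply to it. The stabilizer of a $k$-plane contains $\mathrm{SO}_0(k,1)$, which is nonamenable for $k\ge2$. The remaining claims follow from Theorems \ref{thm:main} and \ref{thm:weak}.
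\end{proof}

\section{Matching independent Poisson point processes on the group}\label{sec:matching}

The purpose of this section is to move the points of one PPP by i.i.d.\ steps in such a way that most of them land on the points of another, independent PPP. We follow \cite[Section 6]{BRR23} and \cite[Section 4]{PT15}.

\begin{lemma}[Partial matching]\label{lem:matching}
Let $q$ be a bounded, compactly supported probability density on $G$, and let $\cR,\cB$ be independent PPPs on $G$ with intensity $\alpha$. Using auxiliary randomness, one can equivariantly assign to each $x\in\cR$ a point $x\zeta_x\in G$ such that
\begin{enumerate}[(i)]
\item given $\cR$, the variables $\zeta_x$, $x\in\cR$, are i.i.d.\ with density $q$;
\item if $\cB':=\{x\zeta_x:x\in\cR\}$, then $\cB\triangle\cB'$ has intensity at most $\sqrt{2\alpha\|q\|_\infty}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give the points of $\cB$ independent uniform heights in $(0,\alpha)$, and add an independent PPP of unit intensity on $G\times(\alpha,\infty)$. The result is a PPP $\cY$ of unit intensity on $G\times\R_+$, independent of $\cR$.

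Call two points $x\ne x'$ of $\cR$ neighbours if $x\,\mathrm{supp}(q)$ meets $x'\,\mathrm{supp}(q)$. Each point has finitely many neighbours. In round $k=1,2,\dots$ every untreated point draws a fresh label, and we treat the set $\cR_k$ of those whose label is smaller than the labels of all their untreated neighbours. Almost surely every point is eventually treated. We condition on $\cR$ and on the sets $\cR_k$, which are independent of $\cY$.

Let $s_0\equiv0$ on $G$. Given $s_{k-1}$, define for $x\in\cR_k$
\[
\eta_x:=\min\Big\{\frac{t-s_{k-1}(y)}{q(x^{-1}y)}\ :\ (y,t)\in\cY,\ t>s_{k-1}(y),\ q(x^{-1}y)>0\Big\}.
\]
Select the minimizing point $(y,t)$, put $\zeta_x:=x^{-1}y$, and let
\[
s_k(\cdot):=s_{k-1}(\cdot)+\sum_{x\in\cR_k}\eta_x\,q(x^{-1}\,\cdot\,).
\]

We claim that, given the first $k$ rounds, the unselected points of $\cY$ form a PPP of unit intensity on the region above the graph of $s_k$. Assume this for $k-1$. Distinct points of $\cR_k$ inspect disjoint regions. The map
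\[
(y,t)\mapsto\Big(x^{-1}y,\ \frac{t-s_{k-1}(y)}{q(x^{-1}y)}\Big)
\]
turns the points inspected by $x$ into a PPP with intensity $q(z)\,dz\,dt$. Its lowest point is $(\zeta_x,\eta_x)$ and has law $q(z)\,dz\otimes\mathrm{EXP}(1)$. Given this point, the other points form a PPP with the same intensity above height $\eta_x$. This proves the claim for $k$. It also shows that the pairs $(\zeta_x,\eta_x)$, $x\in\cR$, are conditionally i.i.d., so (i) holds.

We now remove the conditioning. The functions $s_k$ increase to $s(y)=\sum_{x\in\cR}\eta_xq(x^{-1}y)$. By Campbell's formulas and unimodularity,
\[
\E s(y)=\alpha,\qquad \mathrm{Var}\,s(y)=2\alpha\int q^2\,d\vol\le2\alpha\|q\|_\infty .
\]
A point of $\cB\setminus\cB'$ has height less than $\alpha$ and is never selected. By the claim, the intensity of $\cB\setminus\cB'$ is at most
\[
\lim_{k\to\infty}\E(\alpha-s_k(e))_+=\tfrac12\E|s(e)-\alpha|\le\tfrac12\sqrt{2\alpha\|q\|_\infty}.
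\]
By (i), $\cB'$ has intensity $\alpha$, as does $\cB$. Hence $\cB'\setminus\cB$ has the same intensity as $\cB\setminus\cB'$, and (ii) follows.
\end{proof}

\section{Doubling the length of orbit segments}\label{sec:doubling}

We now prove Lemma \ref{lem:doubling}. The coupling is built in Section \ref{sub:coupling} and its error is estimated in Section \ref{sub:error}. The constants $c,C>0$ depend only on $G$ and $a$.

\subsection{Construction of the coupling}\label{sub:coupling}

Write $\mathfrak g=\mathfrak u\oplus\mathfrak p$, where $\mathfrak u$ and $\mathfrak p$ are the $\Ad(a)$-invariant subspaces that correspond to the eigenvalues of modulus $<1$ and $\ge1$, respectively. Since $\det\Ad(a)=1$, both are nonzero. For $k\ge0$,
\begin{equation}\label{eq:contract}
|\Ad(a)^kX|\le Ce^{-ck}|X|\quad(X\in\mathfrak u),\qquad
|\Ad(a)^{-k}Y|\le C(1+k)^d|Y|\quad(Y\in\mathfrak p).
\end{equation}

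\begin{lemma}[Coordinates]\label{lem:coord}
There is $r_0\in(0,1)$ such that $(X,Y)\mapsto\exp(X)\exp(Y)$ is injective on $\mathfrak u\times\{Y\in\mathfrak p:|Y|\le r_0\}$. In these coordinates, the density of $\vol$ with respect to $dX\,dY$ is bounded away from $0$.
\end{lemma}

\begin{proof}
The space $\mathfrak u$ consists of the matrices $X\in\mathfrak g$ with $a^kXa^{-k}\to0$. It is thus a Lie algebra of nilpotent matrices. By Engel's theorem $N_a:=\exp\mathfrak u$ is a closed unipotent subgroup, and $\exp:\mathfrak u\to N_a$ is a diffeomorphism that carries Lebesgue measure to Haar measure.

The map $Y\mapsto N_a\exp(Y)$ is a diffeomorphism from a neighbourhood of $0$ in $\mathfrak p$ onto an open subset of $N_a\backslash G$. So, for $Y$ in this neighbourhood, $(n,Y)\mapsto n\exp(Y)$ is a diffeomorphism onto an open subset of $G$. The density of $\vol$ in these coordinates is continuous and positive, and by left invariance it does not depend on $n$.
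\end{proof}

Put $M:=T+2L$. Let $X$ be uniform on the image of the unit ball of $\mathfrak u$ under $\Ad(a)^{-L}$. Let $Y$ be independent of $X$ and uniform on the ball of radius $r$ in $\mathfrak p$. The volume of the first set is a constant times $|\det\Ad(a)|_{\mathfrak u}|^{-L}$. By Lemma \ref{lem:coord}, the random element $a^M\exp(X)\exp(Y)$ has a compactly supported density $q$ with
\begin{equation}\label{eq:qbound}
\|q\|_\infty\le Ce^{-cL}r^{-d}.
\end{equation}

Split $\cX$ by fair coin tosses into independent PPPs $\cR$ and $\cB$ with intensity $\alpha$, and apply Lemma \ref{lem:matching} with this $q$. By Lemma \ref{lem:coord} we can write $\zeta_x=a^M\exp(X_x)\exp(Y_x)$ in a unique way. Given $\cR$, the pairs $(X_x,Y_x)$ are i.i.d.\ copies of $(X,Y)$. Define
\[
x':=x\,a^M\exp(X_x)\,a^{-M},\qquad \cX':=\{x':x\in\cR\}.
\]
The construction is equivariant. The points of $\cX'$ are obtained from those of $\cR$ by i.i.d.\ right translations, which preserve $\vol$. Hence $\cX'$ is a PPP with intensity $\alpha$.

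\subsection{Bounding the local discrepancy}\label{sub:error}

The segment of length $M+T=2T+2L$ that starts at $x'$ shadows first the segment of $x$ and then the segment of $x\zeta_x$. Indeed, for $0\le i<T$,
\begin{align}
x'a^i&=xa^i\exp\big(\Ad(a)^{M-i}X_x\big), & |\Ad(a)^{M-i}X_x|&\le Ce^{-cL},\label{eq:shadow1}\\
x\zeta_xa^i&=x'a^{M+i}\exp\big(\Ad(a)^{-i}Y_x\big), & |\Ad(a)^{-i}Y_x|&\le CT^dr.\label{eq:shadow2}
\end{align}
The bounds follow from \eqref{eq:contract}, since $M-i\ge2L$ and $|\Ad(a)^LX_x|\le1$.

For $f\in C^1_c(G)$, the difference $S_{2T+2L}(\cX')(f)-S_T(\cX)(f)$ is the sum of
\begin{align*}
D_1&:=\sum_{x\in\cR}\sum_{i=T}^{M-1}f(x'a^i), &
D_2&:=\sum_{x\in\cR}\sum_{i=0}^{T-1}\big(f(x'a^i)-f(xa^i)\big),\\
D_3&:=\sum_{x\in\cR}\sum_{i=0}^{T-1}\big(f(x'a^{M+i})-f(x\zeta_xa^i)\big), &
D_4&:=S_T(\cB')(f)-S_T(\cB)(f).
\end{align*}
Right invariance of $\vol$ gives $\int|f(g\exp Z)-f(g)|\,d\vol(g)\le C_f|Z|$ for all $Z\in\mathfrak g$. We apply Campbell's formula to $\cR$ with its i.i.d.\ marks $(X_x,Y_x)$ and use \eqref{eq:shadow1} and \eqref{eq:shadow2}. This gives
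\[
\E|D_1|\le2\alpha L\|f\|_1,\qquad \E|D_2|\le C_f\,\alpha Te^{-cL},\qquad \E|D_3|\le C_f\,\alpha T^{d+1}r .
\]
Finally, $\E|D_4|$ is at most $T\|f\|_1$ times the intensity of $\cB\triangle\cB'$. By Lemma \ref{lem:matching}(ii) and \eqref{eq:qbound}, this is at most $C_fT\sqrt{\alpha e^{-cL}r^{-d}}$. Adding the four bounds yields \eqref{eq:doubling}, and Lemma \ref{lem:doubling} is proved. \qed

\section{Compressing coset processes of superlinear growth}\label{sec:compress}

This section contains the proof of Proposition \ref{prop:compress}. In Section \ref{sub:kerr} we recall why a factor of i.i.d.\ has no cheap description. In Section \ref{sub:sparse} we construct a cheap description of a coset process.

\subsection{Factors of i.i.d.\ cannot be compressed}\label{sub:kerr}

Let $\sh$ denote Shannon entropy and $\bh$ the binary entropy function. A process $(\xi_\gamma)_{\gamma\in\Gamma}$ is a \emph{block factor} of $(\omega_\gamma)_{\gamma\in\Gamma}$ with finite window $F\subset\Gamma$ if $\xi_\gamma$ is a fixed measurable function of $(\omega_{\gamma f})_{f\in F}$. Every finite-valued factor can be approximated by block factors with the same alphabet and with arbitrarily small probability of disagreement at $e$.

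\begin{lemma}[cf.\ \cite{K14}]\label{lem:kerr}
Let $\Gamma$ be a countable residually finite group and let $\xi$ be a $\{0,1\}$-valued factor of an i.i.d.\ family $\omega$, with $\sh(\xi_e)>0$. Then there is $\kappa\in(0,1/2)$ with the following property. Let $\omega'$ be an i.i.d.\ family independent of $\omega$, let $\beta$ be a finite-valued factor of $(\omega,\omega')$, and let $\hat\xi$ be a $\{0,1\}$-valued block factor of $\beta$. Then
\[
\sh(\beta_e)\ge\kappa\qquad\text{or}\qquad\prob(\hat\xi_e\ne\xi_e)\ge\kappa .
\]
\end{lemma}

\begin{proof}
Choose $\veps\in(0,1/2)$ and a block factor $\xi'$ of $\omega$, with window $F$, such that
\[
\prob(\xi'_e\ne\xi_e)<\veps\qquad\text{and}\qquad c_1:=\sh(\xi'_e)-\bh(\veps)>0 .
\]
Take $\kappa$ so small that $\kappa+\bh(\kappa)<c_1/|F|^2$, and suppose that both alternatives fail. Replace $\xi$ and $\beta$ by good block approximations, and recompute $\hat\xi$ from the new $\beta$ by the same rule. This preserves the three strict inequalities
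\[
\prob(\xi'_e\ne\xi_e)<\veps,\qquad \sh(\beta_e)<\kappa,\qquad \prob(\hat\xi_e\ne\xi_e)<\kappa .
\]
Now $\xi,\xi',\beta,\hat\xi$ are all block factors of $(\omega,\omega')$.

Take a finite quotient $Q$ of $\Gamma$ into which the union of their windows injects, and apply the same rules to i.i.d.\ variables indexed by $Q$. The joint law at a single site is unchanged. As $\hat\xi$ is a function of $\beta$, Fano's inequality gives
\[
\sh\big((\xi_v)_{v\in Q}\big)\le\sum_{v\in Q}\sh(\beta_v)+\sum_{v\in Q}\sh(\xi_v\mid\hat\xi_v)\le|Q|\,(\kappa+\bh(\kappa)).
\]
On the other hand, let $I\subset Q$ be a maximal set such that the windows $vF$, $v\in I$, are disjoint. Then $|I|\ge|Q|/|F|^2$, and the variables $\xi'_v$, $v\in I$, are independent. Hence
\[
\sh\big((\xi_v)_{v\in Q}\big)\ge\sh\big((\xi'_v)_{v\in I}\big)-\sum_{v\in I}\sh(\xi'_v\mid\xi_v)\ge c_1|Q|/|F|^2,
\]
which contradicts the choice of $\kappa$.
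\end{proof}

\subsection{A sparse description of the cosets}\label{sub:sparse}

\begin{proof}[Proof of Proposition \ref{prop:compress}]
Suppose that a coset process $\Xi$ with intensity $u\nu$ is a $\Gamma$-factor of an i.i.d.\ family $\omega$. Choose a relatively compact coordinate ball $W\subset G/H$ with $\nu(\partial W)=0$ and $0<u\nu(W)<1$. Then
\[
\xi_\gamma:=\ind[\Xi\cap\gamma W\ne\emptyset]
\]
is a factor of $\omega$ with $\sh(\xi_e)>0$. Let $\kappa$ be given by Lemma \ref{lem:kerr}. The sets $\partial_\delta W:=B_\delta W\cap B_\delta W^c$ decrease to $\partial W$ as $\delta\to0$, so we can fix $\delta>0$ with
\begin{equation}\label{eq:delta}
u\nu(\partial_\delta W)<\kappa/2 .
\end{equation}
Fix a compact set $D\subset G$ such that $\Gamma D=G$ and the image $\bar D$ of $D$ in $G/H$ contains $W$. Let $C_0:=\max_D\ell$ and $C_1:=\vol_H(D^{-1}D\cap H)$.

\smallskip
\emph{The description.} For large $R$, put
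\[
\Gamma_R:=\{\gamma\in\Gamma:\ell(\gamma)\le R+2C_0\},\qquad
\eta:=\delta e^{-R-2C_0},\qquad p:=\frac{C_1\log(2/\kappa)}{V(R)} .
\]
The set $\Gamma_R$ is finite, and $\gamma B_\eta\gamma^{-1}\subset B_\delta$ for $\gamma\in\Gamma_R$. Take a maximal family $g_1,\dots,g_n\in D$ for which the sets $B_{\eta/3}g_j$ are disjoint. By \eqref{eq:balls}, the sets $B_\eta g_j$ cover $D$ and $\log n=O(R)$. For $y\in\bar D$, let $j(y)$ be the least $j$ such that $y\in B_\eta\cdot g_jH$.

Let $\omega'_\gamma$ be i.i.d.\ Bernoulli variables with mean $p$, independent of $\omega$. Define
\[
\beta_\gamma:=\begin{cases}\{j(\gamma^{-1}y):y\in\Xi\cap\gamma\bar D\}&\text{if }\omega'_\gamma=1,\\ \emptyset&\text{if }\omega'_\gamma=0.\end{cases}
\]
In words, at a sparse set of sites we record the nearby cosets with precision $\eta$.

Conditionally on $\omega'_e=1$, the size of $\beta_e$ has mean at most $u\nu(\bar D)$, and therefore it has entropy at most $1+u\nu(\bar D)$. Given this size, listing the elements costs at most $\log n$ each. Consequently
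\begin{equation}\label{eq:cheap}
\sh(\beta_e)\le\bh(p)+p\big(1+u\nu(\bar D)(1+\log n)\big)=\bh(p)+O(R/V(R))\to0,\qquad R\to\infty.
\end{equation}

\emph{Decoding.} Let $\hat\xi$ be the block factor of $\beta$ in which $\hat\xi_e=1$ if and only if $\gamma g_jH\in W$ for some $\gamma\in\Gamma_R$ and $j\in\beta_\gamma$. Suppose that $\gamma\in\Gamma_R$ and that $j\in\beta_\gamma$ was produced by $y\in\Xi$. Then $y\in B_\delta\cdot\gamma g_jH$. So, unless $y\in\partial_\delta W$, we have $y\in W$ if and only if $\gamma g_jH\in W$.

It follows that $\hat\xi_e\ne\xi_e$ can occur in only two ways. Either $\Xi$ meets $\partial_\delta W$, or there is $y\in\Xi\cap W$ such that $\omega'$ vanishes on
\[
\Gamma_R(y):=\{\gamma\in\Gamma_R:y\in\gamma\bar D\}.
\]
Write $y=gH$ with $g\in D$. If $h\in H$, $\ell(h)\le R$ and $gh\in\gamma D$, then $\gamma\in\Gamma_R(y)$. Every such $h$ has at least one such $\gamma$, and by \eqref{eq:slice} a single $\gamma$ serves a set of $h$ of measure at most $C_1$. Thus $|\Gamma_R(y)|\ge V(R)/C_1$. Using \eqref{eq:delta} and the independence of $\omega'$ and $\Xi$, we obtain
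\[
\prob(\hat\xi_e\ne\xi_e)<\kappa/2+u\nu(W)\,e^{-pV(R)/C_1}\le\kappa .
\]
For large $R$, this and \eqref{eq:cheap} contradict Lemma \ref{lem:kerr}.
\end{proof}

\section{Recovering the Busemann functions from the tessellation}\label{sec:ipvt}

In this section we prove Theorem \ref{thm:ipvt}. The tessellation might a priori carry less information than the PPP that defines it, so Proposition \ref{prop:compress} has to be complemented by a reconstruction argument.

We use the notation of Section \ref{sub:objects} and write $\Xi=\Xi_u$. Let $G=KAN$ be an Iwasawa decomposition with $AN\subset P$, let $o\in\Sym$ be the point fixed by $K$, and let $\rho$ be the half-sum of the positive roots, counted with multiplicity. The Busemann function $b_0(na\cdot o):=-\rho(\log a)/|\rho|$ has stabilizer $U$, and we identify $G/U$ with its orbit. We need the following standard facts, see \cite[Chapters II.8 and II.10]{BH99} and \cite{FMW23}.

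\begin{enumerate}[(F1)]
\item Each $b\in G/U$ is smooth and convex, with $|\nabla b|=1$. It decreases at unit speed along the geodesic ray that leaves $x$ in the direction $-\nabla b(x)$. Any two such rays stay at bounded distance from each other. If $\nabla b(x)=\nabla b'(x)$ for some $x$, then $b-b'$ is constant.
\item For every $x\in\Sym$, the map $b\mapsto(\nabla b(x),b(x))$ carries $u\nu$ to $c_u\,\sigma_x\otimes e^{2|\rho|s}ds$. Here $c_u>0$ does not depend on $x$, and $\sigma_x$ is the invariant probability measure on an orbit $\Sigma_x$ of the stabilizer of $x$ in the unit tangent sphere. It has no atoms, and $\Sigma_x=-\Sigma_x$.
\end{enumerate}

The formula in (F2) comes from the expression $e^{2\rho(\log a)}\,dk\,da\,dn$ for Haar measure. The symmetry of $\Sigma_x$ holds because the longest element of the Weyl group maps $\rho$ to $-\rho$.

For a unit vector $v$ at $o$, let $\gamma_v$ be the geodesic ray with initial vector $v$. Put $v(b):=-\nabla b(o)$.

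\begin{lemma}[A cell determines its direction]\label{lem:direction}
Almost surely, for every $b\in\Xi$ and every unit vector $v\neq v(b)$ at $o$,
\[
\limsup_{t\to\infty}\frac{\dist(\gamma_v(t),\Sym\setminus C_b)}{t}<\frac12\le
\liminf_{t\to\infty}\frac{\dist(\gamma_{v(b)}(t),\Sym\setminus C_b)}{t}.
\]
\end{lemma}

We postpone the proof and first derive the theorem.

\begin{proof}[Proof of Theorem \ref{thm:ipvt}]
By (F2) and the law of large numbers, there is a Borel set $\Omega_0$ of configurations, of full probability, on which the following hold: the conclusion of Lemma \ref{lem:direction} is true, the vectors $v(b)$, $b\in\Xi$, are distinct, and
\begin{equation}\label{eq:lln}
e^{-2|\rho|s}\,\#\{b\in\Xi:b(o)\le s\}\to c_u/(2|\rho|),\qquad s\to\infty .
\end{equation}
We claim that $\Xi\mapsto\cV$ is injective on $\Omega_0$.

Let $\Xi\in\Omega_0$. The function $m_\Xi:=\min_{b\in\Xi}b$ is locally a finite minimum, so it is continuous and the sets $C_b$ are open. Suppose that $b(x)=m_\Xi(x)$, and follow the ray from $x$ in the direction $-\nabla b(x)$. For every other $b'\in\Xi$, the function $b'-b$ is nondecreasing along this ray and has positive initial slope, by (F1). So the ray lies in $C_b$ at all positive times. In particular, the closures of the cells cover $\Sym$.

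This ray stays at bounded distance from $\gamma_{v(b)}$, and by Lemma \ref{lem:direction} the cell $C_b$ contains balls of diverging radius around $\gamma_{v(b)}(t)$. Hence $C_b$ is nonempty and connected. So the cells are exactly the components of $\Sym\setminus\cV$.

Now let $\Xi,\Xi'\in\Omega_0$ define the same set $\cV$, and hence the same cells. If $b\in\Xi$ and $b'\in\Xi'$ have the same cell, then $v(b)=v(b')$ by Lemma \ref{lem:direction}, so $b'-b$ is constant. The continuous function $m_{\Xi'}-m_\Xi$ is therefore constant on the closure of each cell. It takes countably many values on the connected space $\Sym$, so it is a single constant $s_0$. Thus $\Xi'=\{b+s_0:b\in\Xi\}$, and \eqref{eq:lln} forces $s_0=0$. This proves the claim.

By the Lusin--Souslin theorem there is a Borel map $\Psi$ with $\Psi(\cV)=\Xi$ almost surely. It is equivariant, because $\Xi\mapsto\cV$ is equivariant and the law of $\Xi$ is invariant. If $\cV$ were a $\Gamma$-factor of i.i.d., then $\Xi$ would be one too. But $U$ contains the unipotent group $N$, so this is excluded by Lemma \ref{lem:growth} and Proposition \ref{prop:compress}.
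\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:direction}]
\emph{Lower bound.} Fix $b\in G/U$ and let $x_n:=\gamma_{v(b)}(n)$. By (F2), the probability that some $b'\in\Xi$ has $b'(x_n)\le-\sqrt n$ is summable in $n$. We apply the Borel--Cantelli lemma and the Mecke formula. Almost surely, for every $b\in\Xi$ and all large $n$, all $b'\in\Xi\setminus\{b\}$ satisfy $b'(x_n)>-\sqrt n$. On the other hand $b(x_n)=b(o)-n$. As all the functions are $1$-Lipschitz, $C_b$ contains the open ball of radius $(n-\sqrt n-b(o))/2$ around $x_n$.

\smallskip
\emph{Upper bound.} Fix $c\in(0,1)$ and a maximal $1$-separated set $\mathcal N\subset\Sym$, and write $|x|:=\dist(o,x)$. Call $x\in\mathcal N$ \emph{surrounded} if for every $w\in\Sigma_x$ there is $b'\in\Xi$ with
\[
b'(x)\le\sqrt{|x|}\qquad\text{and}\qquad\langle\nabla b'(x),w\rangle>c .
\]
Cover $\Sigma_x$ by finitely many small caps and use (F2). The probability that $x$ is not surrounded is then at most $C\exp(-c'e^{2|\rho|\sqrt{|x|}})$, with constants independent of $x$. The number of $x\in\mathcal N$ with $|x|\le n$ grows at most exponentially. So almost surely all but finitely many $x\in\mathcal N$ are surrounded.

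Let $x$ be surrounded and let $b\in\Xi$. Choose $b'$ as above for $w=-\nabla b(x)\in\Sigma_x$, and note that $b'\ne b$. Along the ray from $x$ in the direction $-\nabla b'(x)$, the function $b'$ decreases at unit speed, while by convexity $b$ increases at speed at least $c$. Therefore
\[
\dist(x,\Sym\setminus C_b)\le\frac{\big(\sqrt{|x|}-b(x)\big)_+}{1+c}.
\]
Convexity also gives $b(\gamma_v(t))\ge b(o)-t\langle v(b),v\rangle$. Taking $x\in\mathcal N$ within distance $1$ of $\gamma_v(t)$, we find that the upper limit in the lemma is at most $\langle v(b),v\rangle_+/(1+c)$, simultaneously for all $b$ and $v$. Letting $c\to1$ along a sequence gives the bound $\langle v(b),v\rangle_+/2$, which is less than $1/2$ for $v\ne v(b)$.
\end{proof}

\appendix

\section{Growth of closed subgroups}\label{app:growth}

We derive Lemma \ref{lem:growth} from two classical results. First, a noncompact connected Lie group has a closed subgroup isomorphic to $\R$; this is part of the Cartan--Malcev--Iwasawa theorem \cite{I49}. Second, by a theorem of Schur, a torsion subgroup of $\mathrm{GL}_m(\mathbb C)$ is conjugate to a group of unitary matrices \cite[\S36]{CR62}. In particular, a discrete torsion subgroup of $\mathrm{GL}_m(\mathbb C)$ is finite.

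\begin{lemma}\label{lem:cyclic}
If $H$ is not compact, then it has an infinite discrete cyclic subgroup.
\end{lemma}

\begin{proof}
By the first result we may assume that the identity component $H^0$ is compact. Let $E$ be the space of $H^0$-invariant quadratic forms on $\R^N$. Since $H$ normalizes $H^0$, we obtain a homomorphism $\pi:H\to\mathrm{GL}(E)$ that is trivial on $H^0$. It is proper, because $E$ contains a positive definite form and $H$ is closed in $\mathrm{SL}_N(\R)$.

So $\pi(H)$ is closed, noncompact and countable, hence infinite and discrete. By Schur's theorem some $\pi(a)$ has infinite order, and then $\langle a\rangle$ is infinite and discrete.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:growth}]
Let $\langle a\rangle\le H$ be infinite and discrete. For the first assertion we take $a$ from Lemma \ref{lem:cyclic}, and for the second we take the given element.

Suppose that all eigenvalues of $\Ad(a)$ have modulus $1$, so that $\ell(a^k)=O(\log k)$. Take a compact neighbourhood $O$ of $e$ in $H$ with $OO^{-1}\cap\langle a\rangle=\{e\}$. The sets $a^kO$ are disjoint, so $V(R)$ grows at least exponentially. This covers the second assertion.

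Otherwise, since $\det\Ad(a)=1$, there is $\lambda>1$ such that $\Ad(a^k)$ has spectral radius at least $\lambda$ for all $k\ne0$. Choose $O$ so small that $\Ad(g)$ has spectral radius less than $\lambda$ for $g\in OO^{-1}$. The spectral radius is invariant under conjugation, so for each $h\in H$ the sets $a^khO$, $k\in\Z$, are disjoint.

As $H$ is not line-like, $\langle a\rangle$ is not cocompact in $H$. We can therefore choose $h_1,h_2,\ldots\in H$ with $h_j\notin\langle a\rangle h_iOO^{-1}$ for $i<j$. Then all the sets $a^kh_iO$ are disjoint. Counting those with $i\le m$ gives
\[
\liminf_{R\to\infty}V(R)/R\ge m\,\vol_H(O)/\ell(a),
\]
and $m$ is arbitrary.
\end{proof}

\end{document}
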